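\documentclass[reqno,12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\Pp{\mathbb{P}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\X{\mathcal{X}}
\newcommand\Z{\mathcal{Z}}
\newcommand\Ss{\mathcal{S}}

\begin{document}

\title[The GUE Conjecture as a tail bound]{The GUE Conjecture as a tail bound, and an application to almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider Dirichlet polynomials $\sum a(n)n^{-1/2-it}$, of length any fixed power of $T$, whose coefficients depend smoothly on the sizes of the prime factors of $n$. Choose $t$ at random from $[T,2T]$. We show that the GUE Conjecture for the zeros of the Riemann zeta function is equivalent to a tail bound: the limiting probability that such a polynomial exceeds $x(\sum|a(n)|^2/n)^{1/2}$ should tend to zero as $x\to\infty$, uniformly in the polynomial. No rate of decay is needed, and the Riemann hypothesis is not used. If the polynomials are bounded only with some positive probability, the sine process still describes a positive proportion of the zeros.

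As an application, the GUE Conjecture follows if the variance of products of $k$ primes in short intervals is at most an absolute constant times the mean. On the Riemann hypothesis the converse holds too. Both results rest on a characterization of the sine process by an inequality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Rodgers \cite{Ro1} used tail bounds to pass from the GUE Conjecture to averages of ratios of the zeta function. Here we show that a suitable tail bound already contains the whole of the GUE Conjecture.

Write the non-trivial zeros, with multiplicity, as $1/2+i\gamma$. We do not assume the Riemann hypothesis (RH), so $\gamma$ may be complex. For $t$ uniformly distributed on $[T,2T]$, let $\Z_T$ be the random multiset of points $\frac{\log T}{2\pi}(\gamma-t)$. Put $K(y)=\sin(\pi y)/\pi y$, and let $\Ss$ be the sine process, the point process on $\R$ with correlation functions $\det(K(y_j-y_l))$.

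\begin{conj}[GUE Conjecture]\label{GUE}
For every $k$ and every continuous, compactly supported $\eta:\R^k\to\R$, as $T\to\infty$,
$$
\E\sum_{\substack{z_1,\dots,z_k\in\Z_T\\ \mathrm{distinct}}}\eta(\Re z_1,\dots,\Re z_k)\longrightarrow\int_{\R^k}\eta(y)\det_{k\times k}\big(K(y_j-y_l)\big)\,d^ky .
$$
\end{conj}

Here `distinct' refers to positions in the list of zeros.

A \emph{profile} of degree at most $d$ is a list $F=(F_0,\dots,F_d)$, with $F_0\in\C$ and $F_k$ a symmetric function in $C_c^\infty((0,\infty)^k)$. If $n=p_1\cdots p_k$ is squarefree and $k\le d$, set
$$
a_F(n):=F_k\Big(\frac{\log p_1}{\log T},\dots,\frac{\log p_k}{\log T}\Big),
$$
and otherwise set $a_F(n):=0$. Define
$$
D_F(t):=\sum_n\frac{a_F(n)}{n^{1/2+it}},\qquad
\|F\|^2:=\sum_k\frac1{k!}\int|F_k(u)|^2\,\frac{du_1\cdots du_k}{u_1\cdots u_k}.
$$
The prime number theorem gives $\sum|a_F(n)|^2/n\to\|F\|^2$. So $\|F\|$ is the size that square-root cancellation suggests for $D_F$.

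\begin{theorem}[The GUE Conjecture as a tail bound]\label{main}
The GUE Conjecture is true if and only if
\begin{equation}\label{tail}
\lim_{x\to\infty}\ \sup_F\ \limsup_{T\to\infty}\ \Pp\big(|D_F(t)|>x\|F\|\big)=0 .
\end{equation}
In that case the supremum is at most $x^{-2}$.
\end{theorem}

The condition \eqref{tail} involves no main term, no sharp constant and no random matrix. The profile is fixed while $T\to\infty$, so nothing is asked about the rate of convergence in $T$.

\textbf{Remark:} We do not prove \eqref{tail}, and so we do not prove the GUE Conjecture. For polynomials of length at most $T^{1-\epsilon}$ the bound follows from the mean value theorem, and for each single $F$ of any length it follows from Section \ref{2}. What is open is its uniformity in $F$.

Theorem \ref{main} is one case of a formula that measures how much of the conjecture is true. Call the subsequential limits in law of $\Z_T$ \emph{limit processes}. Let $c^*\in[0,1]$ be the largest number such that the law of every limit process is at least $c^*$ times the law of $\Ss$. The GUE Conjecture says that $c^*=1$ (Lemma \ref{limits}).

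\begin{theorem}[The proportion of GUE statistics]\label{proportion}
Let $x_d\to\infty$ with $x_d=e^{o(d)}$. Then
$$
\lim_{d\to\infty}\ \inf_{\deg F\le d}\ \liminf_{T\to\infty}\ \Pp\big(|D_F(t)|\le x_d\|F\|\big)=c^* .
$$
\end{theorem}

\begin{cor}\label{gaps}
Suppose there are constants $x$ and $c>0$ such that
$$
\liminf_{T\to\infty}\Pp\big(|D_F(t)|\le x\|F\|\big)\ge c
$$
for every $F$. Then for any $0\le a<b$, a positive proportion of the gaps between consecutive ordinates lie between $a$ and $b$ times the average gap. In particular there are arbitrarily small and arbitrarily large normalized gaps, and the Alternative Hypothesis (that these gaps cluster at half-integers) is false.
\end{cor}

\subsection{}
We turn to the application. Let $\mathcal W_k$ be the set of non-zero profiles that have only a component $F_k$, with $0\le F_k\le1$. For $F\in\mathcal W_k$, the sum
$$
A(y):=\sum_{y<n\le y+y/T}a_F(n)
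$$
is a smoothed count of the integers in a short interval that have $k$ prime factors of prescribed sizes. We measure its mean and variance by
$$
M_T(F):=\int_0^\infty A(y)\,\frac{dy}{y^2},\qquad
V_T(F):=\inf_m\int_0^\infty|A(y)-m(y)|^2\,\frac{dy}{y^2}.
$$
The infimum is over main terms $m(y)=\int_{-\sqrt T}^{\sqrt T}g(t)y^{1/2+it}\,dt$ with $g\in L^2$. These vary only on scales much longer than the interval, and allowing all of them spares us from choosing one. Put
$$
C_k:=\sup_{F\in\mathcal W_k}\ \limsup_{T\to\infty}\frac{V_T(F)}{M_T(F)} .
$$

\begin{theorem}[Variance of almost primes]\label{variance}
If the $C_k$ are bounded, or merely finite with $C_k\le e^{o(k)}$, then the GUE Conjecture is true. Conversely, RH and the GUE Conjecture imply $C_k\le 1$ for all $k$.
\end{theorem}

On RH, then, the GUE Conjecture says exactly that almost primes fluctuate no more than a Poisson process does, up to a constant. By \cite[Th.~1.7]{Ro1}, this bound also implies the Local Ratios Conjecture with real translations.

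Behind these results is a theorem about point processes. For $f\in C_c^\infty(0,\infty)$ and a point process $\X$, put
$$
\tilde f(z):=\int_0^\infty f(u)e(uz)\,\frac{du}u,\qquad X(f):=-\sum_{z\in\X}\tilde f(z).
$$
Let $Z(f)$ be the centered, rotation invariant complex Gaussian process that is linear in $f\in L^2(du/u)$ and has $\E|Z(f)|^2=\int|f|^2\,du/u$. The admissible processes below (Definition \ref{adm}) are stationary processes of density one that satisfy some mild moment conditions.

\begin{theorem}[An extremal property of the sine process]\label{sine}
An admissible point process $\X$ is the sine process if and only if
\begin{equation}\label{dom}
\E\big|P\big(X(f_1),\dots,X(f_m)\big)\big|^2\le\E\big|P\big(Z(f_1),\dots,Z(f_m)\big)\big|^2
\end{equation}
for all $m$, all $f_j\in C_c^\infty(0,\infty)$ and all $P\in\C[w_1,\dots,w_m]$.
\end{theorem}

\subsection{}
Montgomery \cite{Mo} and Rudnick and Sarnak \cite{RuSa} established the GUE correlations for test functions of restricted Fourier support, which correspond to polynomials shorter than $T$. That information is compatible with the Alternative Hypothesis, as shown by Lagarias and Rodgers \cite{LaRo} and independently by Tao.

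The earlier routes to the full conjecture that we know of all start from asymptotic formulas. On RH, Goldston and Montgomery \cite{GoMo} proved that the strong pair correlation conjecture is equivalent to an asymptotic for the variance of primes in short intervals. Bogomolny and Keating \cite{BoKe} derived all correlations heuristically from the Hardy--Littlewood conjecture, and Conrey and Snaith \cite{CoSn} derived them from the Ratios Conjecture. Farmer, Gonek, Lee and Lester \cite{FGLL} related them to almost primes, and Rodgers \cite{Ro3} showed on RH that the GUE Conjecture is equivalent to a family of asymptotic formulas involving primes. See \cite{BCIS} for recent work on the corresponding mean values. That pair correlation forces almost all zeros onto the critical line was shown in \cite{GLSS}.

The nearest antecedent of Theorem \ref{variance} is in $\mathbb F_q[T]$ as $q\to\infty$. There Rodgers \cite{Ro2} evaluated the short interval variance of every function of factorization type, and observed that the evaluation is equivalent to an equidistribution theorem of Katz. His formula shows that the variance never exceeds the diagonal contribution. Our point is that, for the zeta function, such an inequality suffices by itself, even with an unknown constant.

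Other characterizations of the sine process use the free energy \cite{EHL} or the loop equations \cite{BoHu}. Our proof uses neither. We take the use of Giambelli's identity for ratios from Borodin, Olshanski and Strahov \cite{BOS}, and test functions of small variance from Ghosh and Peres \cite{GhPe}. The sum rule in Section \ref{3} extends the one used for pairs by Gallagher and Mueller \cite{GaMu}. Random sums of translates are a device of Stein \cite{St}, and we also use the familiar tensor power trick.

\subsection{}
Here is an outline of the argument. By the explicit formula, $X(f)$ is a limit of sums over primes. The variable $Z(f)$ is what these sums would become if the numbers $p^{-it}$ were independent. We test \eqref{dom} on a $k\times k$ determinant whose entries are the local analogues of ratios of the zeta function.

When the denominators approach the critical line, the mean square of this determinant counts $k$-tuples of zeros. The numerators contain only frequencies in $[0,1]$, because the zeros have density one. We may therefore discard all other frequencies before passing to the Gaussian model, and the Gaussian mean square is then exactly $\det(K(y_j-y_l))$. So every correlation function is at most that of the sine process. A sum rule shows that there is no room for a deficit.

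To weaken \eqref{dom} to a tail bound, suppose it fails for one polynomial. A product of many distant translates of this polynomial violates it by an exponentially large factor. A random sum of such products is then large not only in mean square, but with probability bounded below.

\textbf{Notation:} We write $e(y)=e^{2\pi iy}$ and $\hat h(u)=\int h(y)e(-uy)\,dy$, and use $\ll$ and $O(\cdot)$ as usual. In $k$ variables, $du/u$ stands for $\prod du_j/u_j$. RH is used only for the converse in Theorem \ref{variance}.

\section{Limit processes and Dirichlet polynomials}\label{2}

\subsection{}
A configuration is a locally finite multiset $\X\subset\C$, and we give configurations the vague topology. Set
$$
\Omega(\X):=\sum_{z\in\X}\frac{e^{|\Im z|}}{(1+|\Re z|)^{2}} .
$$
Let $\Delta(y):=\#\{z\in\X:0<\Re z\le y\}-y$ for $y\ge0$, and $\Delta(y):=|y|-\#\{z\in\X:y<\Re z\le0\}$ for $y<0$.

\begin{dfn}\label{adm}
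A random configuration is \emph{admissible} if its law is invariant under real translations, it is almost surely symmetric under conjugation, $\E\,\Omega<\infty$, and $\E|\Delta(y)|^{2k}\ll_k\log^k(2+|y|)$ for every $k$.
\end{dfn}

The real parts of an admissible process have intensity one, since $\E\Delta(y)$ is linear in $y$.

We quote two unconditional estimates. Selberg's density theorem \cite[Th.~9.19(C)]{Ti} states that, uniformly for $y\ge0$,
\begin{equation}\label{selberg}
\#\{\gamma:|\Re\gamma|\le T,\ |\Im\gamma|\ge y\}\ll T^{1-y/4}\log T .
\end{equation}
Fujii \cite{Fu} (see also \cite{Ts}) proved that, with $S(t)=\frac1\pi\arg\zeta(1/2+it)$ and $0<h<1$,
\begin{equation}\label{fujii}
\E|S(t+h)-S(t)|^{2k}\ll_k\log^k(2+h\log T).
\end{equation}

\begin{lem}\label{limits}
We have $\E\,\Omega(\Z_T)\ll1$. Every sequence $T\to\infty$ has a subsequence along which $\Z_T$ converges in law, and the limit is admissible. The GUE Conjecture holds if and only if every limit process is $\Ss$.
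\end{lem}

\begin{proof}
A zero with $|\Re\gamma|\le3T$ contributes $O(T^{|\Im\gamma|/2\pi}/(T\log T))$ to $\E\,\Omega(\Z_T)$. As $1/2\pi<1/4$, these contributions sum to $O(1)$ by \eqref{selberg}. The other zeros contribute $O(T^{1/4\pi-1}\log T)$. This gives tightness, and Fatou's lemma gives $\E\,\Omega<\infty$ for a limit.

A limit is stationary because a bounded translation of $\Z_T$ amounts to changing $t$ by $O(1/\log T)$. It is symmetric by the functional equation. The bound for $\Omega$ prevents points from escaping vertically, so the real parts converge in law as well. By \eqref{fujii} and the Riemann--von Mangoldt formula, the limit satisfies the bound for $\Delta$, and the sums in Conjecture \ref{GUE} are uniformly integrable.

The conjecture therefore says that the real parts of every limit have the correlation functions of $\Ss$. These determine the law \cite[Lemma 4.2.6]{HKPV}. If the real parts form a simple process, then all points are real by symmetry.
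\end{proof}

\subsection{}
Suppose $f$ is supported in $[1/B,B]$, and let $j=\lceil2\pi B\rceil$. Integration by parts gives $\tilde f(z)\ll_B\|f\|_{C^{2j+1}}e^{j|\Im z|}(1+|z|)^{-2j-1}$. Hence, for $L\ge0$,
\begin{equation}\label{decay}
\sum_{z\in\X,\ |z|\ge L}|\tilde f(z)|\ll_B\|f\|_{C^{2j+1}}\frac{\Omega(\X)^j}{1+L}.
\end{equation}
So $X(f)$ is defined whenever $\Omega(\X)<\infty$. More generally, for a profile $F$ we put
$$
F(\X):=\sum_k\frac{(-1)^k}{k!}\sum_{z_1,\dots,z_k\in\X}\int F_k(u)\,e(u_1z_1+\dots+u_kz_k)\,\frac{du}u ,
$$
where the $z_j$ need not be distinct.

Choose $B$ large and a smooth $\chi$ supported in $[1/B,B]$, with $\chi^{\otimes k}=1$ on the support of each $F_k$. Put $f_m(u)=\chi(u)e(mu/B)$. A Fourier series gives
\begin{equation}\label{fourier}
F_k=\sum_{m\in\mathbb Z^k}c_m\,f_{m_1}\otimes\dots\otimes f_{m_k},\qquad
F(\X)=\sum_k\frac1{k!}\sum_{m\in\mathbb Z^k}c_m\prod_{j=1}^kX(f_{m_j}),
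\end{equation}
with $c_m$ symmetric and rapidly decreasing.

By a \emph{polynomial} we mean an element $P$ of the symmetric algebra of $C_c^\infty(0,\infty)$. It can be evaluated at $X$ or at $Z$. We identify the monomial $f_1\cdots f_k$ with the profile $\sum_{\sigma\in\mathfrak S_k}f_{\sigma(1)}\otimes\dots\otimes f_{\sigma(k)}$. Then $P(X)=P(\X)$, and Wick's formula gives $\E|P(Z)|^2=\|P\|^2$. In this notation \eqref{dom} reads $\E|P(\X)|^2\le\|P\|^2$.

\begin{lem}\label{poly}
For $t\in[T,2T]$,
\begin{equation}\label{pointwise}
D_F(t)\ll\|F\|_{C^j}\big(1+\Omega(\Z_T)\big)^j,
\end{equation}
where $j$ and the implied constant depend only on the degree and supports of $F$. If $\Z_T\to\X$ in law along a sequence, then $D_F(t)\to F(\X)$ in law along that sequence.
\end{lem}

\begin{proof}
Let $Q_j(f):=\sum_pf(\log p/\log T)\,p^{-j(1/2+it)}$. For $j\ge2$ we have $Q_j(f)\ll_B\|f\|_\infty$. The mean value theorem $\E|\sum b_nn^{-it}|^2\ll\sum|b_n|^2(1+n/T)$ of \cite{MoVa} shows that $Q_j(f)\to0$ in probability for such $j$.

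The explicit formula reads
$$
\sum_{j\ge1}\frac1jQ_j\big(f(j\,\cdot)\big)=\int f(u)T^{u(1/2-it)}\frac{du}u-\sum_\rho\int f(u)T^{u(\rho-1/2-it)}\frac{du}u ,
$$
where $\rho$ runs over all zeros. The first integral, the trivial zeros and the terms $j\ge3$ are $o(1)$. The non-trivial zeros give $X(f)$ for the configuration $\Z_T$. So $Q_1(f)-X(f)$ is bounded by a seminorm of $f$, and tends to $0$ in probability.

Now expand $F$ as in \eqref{fourier}. By inclusion and exclusion, the sum over distinct primes $p_1,\dots,p_k$ is $\prod_jQ_1(f_{m_j})$ plus $O_k(1)$ products, each containing a factor $Q_j$ with $j\ge2$. With \eqref{decay} this proves \eqref{pointwise}, and shows that $D_F(t)-F(\Z_T)\to0$ in probability. Finally $F(\Z_T)\to F(\X)$ in law, since $\Omega(\Z_T)$ is tight and \eqref{decay} lets us discard distant points.
\end{proof}

\section{Characterizing the sine process: a proof of Theorem \ref{sine}}\label{3}

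\subsection{}
We first check that $\Ss$ satisfies \eqref{dom}, by an argument familiar from \cite{DiEv}. Let $\xi_1,\xi_2,\dots$ be independent, centered, rotation invariant complex Gaussians with $\E|\xi_m|^2=m$. Substitute $\xi_m$ for the $m$-th power sum in the ring of symmetric functions. This turns the Hall inner product into the $L^2$ inner product, so the Schur functions $s_\lambda(\xi)$ are orthonormal \cite[\S I.4]{Ma}.

Let $g\in U(N)$ be Haar distributed, with eigenvalues $e(\theta_j)$. The process $\{N(\theta_j+\nu):j\le N,\ \nu\in\mathbb Z\}$ has intensity one and converges in law to $\Ss$. For this process, Poisson summation gives
$$
X(f)=-\sum_{m\ge1}f(m/N)\,\frac{\mathrm{Tr}(g^m)}m .
$$
So $P(X)$ is a symmetric function $\sum c_\lambda s_\lambda$ of the eigenvalues. Its mean square is
$$
\sum_{\ell(\lambda)\le N}|c_\lambda|^2\le\E\Big|\sum_\lambda c_\lambda s_\lambda(\xi)\Big|^2 .
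$$
The covariances of the Gaussians $\sum f(m/N)\xi_m/m$ are Riemann sums for those of $Z(f)$, so the right side tends to $\|P\|^2$. By \eqref{decay} and Fatou's lemma, $\Ss$ satisfies \eqref{dom}. Truncating \eqref{fourier} and using Fatou's lemma again, we get
\begin{equation}\label{sinebound}
\E|F(\Ss)|^2\le\|F\|^2\quad\text{for every profile }F .
\end{equation}

\subsection{}
For the rest of this section $\X$ is admissible and satisfies \eqref{dom}. We state three lemmas, deduce the theorem, and then prove the lemmas.

\begin{lem}\label{real}
Almost surely every point of $\X$ is real.
\end{lem}

\begin{lem}\label{smallvar}
For a real Schwartz function $h$, the variance of $\sum_{y\in\X}h(y)$ is at most $4\int_0^\infty u|\hat h(u)|^2\,du$.
\end{lem}

By the Borel--Cantelli lemma and the monotonicity of $\Delta(y)+y$, we have $\Delta(y)=O(1+|y|^{3/4})$ almost surely. Hence
$$
\Lambda(\alpha):=e^{-\alpha/2}\lim_{V\to\infty}\prod_{y\in\X,\ |y|\le V}\frac{\alpha-2\pi iy}{1-2\pi iy}
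$$
is an entire function whose zeros are the points $2\pi iy$; compare \cite[\S3]{Ro1}. For $\Re\beta>0$ define
$$
R(\alpha,\beta):=\frac1{\beta-\alpha}\Big(\frac{\Lambda(\alpha)}{\Lambda(\beta)}-1\Big),
$$
which is entire in $\alpha$.

\begin{lem}[Bound for determinants of ratios]\label{detbound}
For real $y_1,\dots,y_k$ and $0<\epsilon<1$,
$$
(2\epsilon)^k\,\E\Big|\det_{k\times k}R(2\pi iy_j,\ \epsilon+2\pi iy_l)\Big|^2\le\det_{k\times k}\big(K(y_j-y_l)\big).
$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{sine}]
We first show that $\X$ is simple. Let $w$ be a point of multiplicity $m$, and put $y=w+\epsilon s/2\pi$. As $\epsilon\to0$, locally uniformly in $s$,
\begin{equation}\label{local}
\epsilon R(2\pi iy,\epsilon+2\pi iy)\to b(s)^m-1,\qquad b(s):=1-\frac1{1+is}.
\end{equation}
Multiply the case $k=1$ of Lemma \ref{detbound} by a function $h\in C_c(\R)$ with $h\ge0$, and integrate. Fatou's lemma gives
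\begin{equation}\label{mult}
\E\sum_wc_{m(w)}h(w)\le\int h=\E\sum_wm(w)h(w),
\end{equation}
where the sums are taken without multiplicity and $c_m:=\frac1\pi\int|1-b(s)^m|^2\,ds$.

We have $|1-b^m|^2=2\Re(1-b^m)-(1-|b|^{2m})$. Since $\int(1+is)^{-j}ds=0$ for $j\ge2$, the binomial theorem gives $\int\Re(1-b^m)\,ds=\pi m$. Also $1-|b|^{2m}\le m/(1+s^2)$, and this is strict when $m\ge2$ and $s\ne0$. Thus $c_1=1$ and $c_m>m$ for $m\ge2$. So \eqref{mult} forces $\X$ to be simple.

Next let $w_1,\dots,w_k$ be distinct points of $\X$, and put $y_j=w_j+\epsilon s_j/2\pi$. As the zeros of $\Lambda$ are simple, the off-diagonal entries of the matrix in Lemma \ref{detbound} stay bounded as $\epsilon\to0$. By \eqref{local}, $\epsilon^k$ times its determinant tends to $\prod_j(-1)/(1+is_j)$. Integrating against $h\in C_c(\R^k)$ with $h\ge0$, we get as before
$$
\E\sum_{\substack{w_1,\dots,w_k\in\X\\ \mathrm{distinct}}}h(w_1,\dots,w_k)\le\int h(y)\det\big(K(y_j-y_l)\big)\,d^ky .
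$$
So $\X$ has correlation functions $\rho_k$, and these are at most the correlation functions $\rho_k^\Ss$ of $\Ss$.

We prove equality by induction. We know $\rho_1=\rho_1^\Ss=1$. Suppose $\rho_k=\rho^\Ss_k$. Take $\varphi\in C_c(\R^k)$ with $\varphi\ge0$, and let $Y$ be the sum of $\varphi$ over $k$-tuples of distinct points. It is square integrable by admissibility. Let
$$
h_L(y):=\frac1L\sum_{j=1}^Le^{-\pi y^2/4^j},\qquad H_L:=\sum_{y\in\X}h_L(y).
$$
Then $h_L\to1$ pointwise, and
$$
\int_0^\infty u|\hat h_L(u)|^2\,du\le\frac1{L^2}\sum_{j,l\le L}2^{-|j-l|}\ll\frac1L .
$$
By Lemma \ref{smallvar}, $\mathrm{Cov}(Y,H_L)\to0$. The same holds for $\Ss$, where the variance of $H_L$ is $\int\min(|u|,1)|\hat h_L|^2$. Computing $\E\,YH_L$ in two ways gives
\begin{multline*}
\iint\varphi(w)h_L(y)\rho_{k+1}(w,y)\,d^kw\,dy\\
=\mathrm{Cov}(Y,H_L)+\int\varphi(w)\Big(\int h_L-\sum_{j=1}^kh_L(w_j)\Big)\rho_k(w)\,d^kw .
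\end{multline*}
Subtract this from the same identity for $\Ss$. The last terms cancel, so
$$
\iint\varphi(w)h_L(y)\big(\rho^\Ss_{k+1}-\rho_{k+1}\big)(w,y)\,d^kw\,dy\to0 .
$$
The integrand is non-negative, so Fatou's lemma gives $\rho_{k+1}=\rho_{k+1}^\Ss$ almost everywhere. These correlation functions determine the law.
\end{proof}

\subsection{}
It remains to prove the lemmas.

\begin{proof}[Proof of Lemma \ref{real}]
Fix $\phi_0\in C_c^\infty(1,2)$ with $\phi_0\ge0$ and $\int\phi_0=1$. For rational $v$, let $\phi(u)=\phi_0(u)e(-vu)$ and $q(z)=\int\phi(u)e(uz)\,du$. Put $f_j(u)=u\,\phi^{*j}(u)$, where $\phi^{*j}$ is the $j$-fold convolution. Then $X(f_j)=-\sum_zq(z)^j$. By \eqref{dom} and Young's inequality,
$$
\E|X(f_j)|^2\le\int u|\phi^{*j}(u)|^2\,du\le2j\|\phi\|_2^2 .
$$
So almost surely $\sum_jX(f_j)w^{j-1}$ converges for $|w|<1$. Near $w=0$ it equals $-\sum_zq(z)/(1-wq(z))$. Since $\sum_z|q(z)|<\infty$, this function is meromorphic, with a pole at $1/q(z)$ whenever $q(z)\ne0$. Hence $|q(z)|\le1$ for all $z\in\X$.

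Almost surely this holds for all rational $v$, and so for all real $v$. Taking $v=\Re z$ gives $\int\phi_0(u)e^{-2\pi u\Im z}du\le1$, so $\Im z\ge0$. Symmetry under conjugation completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smallvar}]
We prove a little more, for later use. By \eqref{dom}, the map $P(Z)\mapsto P(X)$ extends to a linear contraction $\Phi$ on the $L^2$ closure of the variables $P(Z)$.

Suppose $f(u)=ug(u)$, where $g$ is the restriction to $[0,\infty)$ of a Schwartz function. Then $\tilde f(y)\ll(1+|y|)^{-1}$ and $\tilde f'(y)\ll(1+|y|)^{-2}$ on $\R$. Define
$$
X(f):=\int\tilde f'(y)\Delta(y)\,dy=\lim_{V\to\infty}\Big(\int_{-V}^V\tilde f(y)\,dy-\sum_{y\in\X,\ |y|\le V}\tilde f(y)\Big).
$$
This agrees with the old definition when $f\in C_c^\infty(0,\infty)$, since then $\int\tilde f=0$. We claim that
\begin{equation}\label{extend}
\Phi\big(Z(f)\big)=X(f),\qquad\Phi\big(e^{Z(f)}\big)=e^{X(f)} .
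\end{equation}

Let $\psi\in C_c^\infty(\R)$ equal $1$ near $0$, and put $f_\delta(u)=f(u)(\psi(\delta u)-\psi(u/\delta))$. Then $f_\delta\to f$ in $L^2(du/u)$ as $\delta\to0$. The transform of $f(u)(1-\psi(\delta u))$ tends to $0$ in the Schwartz space. The transform of $f(u)\psi(u/\delta)$ has derivative $O(\delta^2(1+\delta|y|)^{-2})$. As $\E\Delta(y)^2\ll\log(2+|y|)$, it follows that $X(f_\delta)\to X(f)$ in $L^2$.

For each $j$ we therefore have $Z(f_\delta)^j\to Z(f)^j$ in $L^2$ and $X(f_\delta)^j\to X(f)^j$ in probability. So $\Phi(Z(f)^j)=X(f)^j$. The exponential series for $e^{Z(f)}$ converges in $L^2$, and \eqref{extend} follows.

For the lemma, take $f(u)=u\hat h(u)$. Then $h=2\Re\tilde f$, and so $\sum h(y)-\int h=-2\Re X(f)$. Now use $\E|X(f)|^2\le\E|Z(f)|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{detbound}]
For $\alpha\ne\beta$ in the right half-plane, let $f_{\alpha,\beta}(u)=e^{-\alpha u}-e^{-\beta u}$. Then
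$$
\tilde f_{\alpha,\beta}(y)=\log\frac{\beta-2\pi iy}{\alpha-2\pi iy},\qquad\lim_{V\to\infty}\int_{-V}^V\tilde f_{\alpha,\beta}(y)\,dy=\frac{\beta-\alpha}2 ,
$$
so that $\exp X(f_{\alpha,\beta})=\Lambda(\alpha)/\Lambda(\beta)$. Put $R^Z(\alpha,\beta):=(\exp Z(f_{\alpha,\beta})-1)/(\beta-\alpha)$. A determinant with such entries is a linear combination of exponentials $e^{Z(f)}$. So \eqref{extend} gives
\begin{equation}\label{transfer}
\Phi\big(\det R^Z(\alpha_j,\beta_l)\big)=\det R(\alpha_j,\beta_l).
\end{equation}

\emph{The Gaussian covariance.} We claim that
\begin{equation}\label{gauss}
\E\,\det R^Z(\alpha_j,\beta_l)\ \overline{\det R^Z(\alpha'_j,\beta_l)}=\det\Big(\frac1{\alpha_j+\overline{\alpha'_l}}\Big)\det\Big(\frac1{\beta_j+\overline{\beta_l}}\Big).
\end{equation}
Write $z(\alpha)=(1-\alpha)/(1+\alpha)$ and $H(z)=\exp\sum_m\xi_mz^m/m$. The Gaussian families $Z(f_{\alpha,\beta})$ and $\log H(z(\alpha))-\log H(z(\beta))$ both have covariance
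$$
\log\frac{(\alpha+\overline{\beta'})(\beta+\overline{\alpha'})}{(\alpha+\overline{\alpha'})(\beta+\overline{\beta'})},
$$
so we may replace the first by the second.

In Frobenius notation, Pieri's rule and Giambelli's identity \cite[\S I.3]{Ma} give
$$
\frac{H(z)}{H(w)}=1+(z-w)\sum_{a,b\ge0}s_{(a|b)}\,z^a(-w)^b,\qquad\det\big(s_{(a_j|b_l)}\big)=s_{(a_1,\dots,a_k|b_1,\dots,b_k)},
$$
the Schur functions being evaluated at $\xi$. Let $\varphi_a(\alpha):=\sqrt2\,z(\alpha)^a/(1+\alpha)$. Then
$$
R^Z(\alpha,\beta)=\sum_{a,b}(-1)^bs_{(a|b)}\varphi_a(\alpha)\varphi_b(\beta),\qquad\sum_a\varphi_a(\alpha)\overline{\varphi_a(\alpha')}=\frac1{\alpha+\overline{\alpha'}} .
$$
By the Cauchy--Binet formula,
$$
\det R^Z(\alpha_j,\beta_l)=\sum_{\substack{a_1>\dots>a_k\\ b_1>\dots>b_k}}(-1)^{\sum b_l}s_{(a_1,\dots,a_k|b_1,\dots,b_k)}\det\big(\varphi_{a_l}(\alpha_j)\big)\det\big(\varphi_{b_l}(\beta_j)\big).
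$$
The Schur functions are orthonormal, so a second use of Cauchy--Binet gives \eqref{gauss}.

\emph{Restricting the frequencies.} By \eqref{transfer} and \eqref{gauss} with $k=1$, we have $\E|R(\alpha,1/4)|^2\le2$ for $\Re\alpha\ge1/2$. So $|R(\alpha,1/4)|^2(1+|\alpha|)^{-4}$ is almost surely integrable over that half-plane. By subharmonicity, $\Lambda(\alpha)\ll(1+|\alpha|)^3$ for $\Re\alpha\ge1$, with a random constant.

The product formula shows that $|e^{\alpha/2}\Lambda(\alpha)|$ is even in $\Re\alpha$ and increasing in $|\Re\alpha|$. Hence, for fixed $\beta$ and all $\alpha\in\C$,
$$
R(\alpha,\beta)\ll(1+|\alpha|)^3\max(1,e^{-\Re\alpha}).
$$
By the Paley--Wiener--Schwartz theorem, $R(\cdot,\beta)$ is the Laplace transform of a distribution supported in $[0,1]$.

Let $\chi\in C_c^\infty(\R)$ be real and equal to $1$ near $[0,1]$. Put $\kappa(y)=\int\chi(u)e^ue(-uy)\,du$, so that
\begin{equation}\label{kappa}
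\int\kappa(y-v)\,e^{-(1+2\pi iv)u}\,dv=\chi(u)e^{-2\pi iyu}.
\end{equation}
It follows that $R(2\pi iy,\beta)=\int\kappa(y-v)R(1+2\pi iv,\beta)\,dv$. Apply this in each row, with $\beta_l=\epsilon+2\pi iy_l$, and use \eqref{transfer}. We find
$$
\det R(2\pi iy_j,\beta_l)=\Phi\Big(\int_{\R^k}\prod_j\kappa(y_j-v_j)\,\det R^Z(1+2\pi iv_j,\beta_l)\,d^kv\Big).
$$
Here $\Phi$ commutes with the integral because, by \eqref{gauss}, the Gaussian determinant is a bounded continuous function of $v$ with values in $L^2$.

We compute the mean square of the integral from \eqref{gauss} and \eqref{kappa}, writing $1/(\alpha+\overline{\alpha'})=\int_0^\infty e^{-\alpha u}e^{-\overline{\alpha'}u}du$. Since $\Phi$ is a contraction,
$$
\E\big|\det R(2\pi iy_j,\beta_l)\big|^2\le\det\Big(\int_0^\infty\chi(u)^2e\big((y_l-y_j)u\big)\,du\Big)\det\Big(\frac1{\beta_j+\overline{\beta_l}}\Big).
$$
The second determinant is at most $(2\epsilon)^{-k}$, by Hadamard's inequality. As $\chi$ decreases to $\mathbf 1_{[0,1]}$, the entries of the first tend to $e((y_l-y_j)/2)K(y_j-y_l)$. The phases do not affect the determinant, and the lemma follows.
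\end{proof}

\section{From tails to mean squares: a proof of Theorems \ref{main} and \ref{proportion}}\label{4}

\subsection{}
Let $\tau_y$ be the automorphism of the algebra of polynomials that sends $f(u)$ to $f(u)e(-uy)$. It preserves norms, and $(\tau_yP)(\X)=P(\X-y)$. Suppose $\|P\|=1$, and let $y_1,\dots,y_r$ be independent and uniform on $[0,Y]$. Then for fixed $r$,
\begin{equation}\label{mixing}
\lim_{Y\to\infty}\E\Big\|\prod_{i=1}^r\tau_{y_i}P\Big\|^2=1 .
\end{equation}
Indeed, by Wick's formula the squared norm is a polynomial in the covariances of the Gaussians involved. These are bounded, and those coming from different factors tend to $0$ as the $y_i$ separate, by the Riemann--Lebesgue lemma.

\begin{prop}\label{amplify}
Let $\X$ be admissible, let $x_d=e^{o(d)}$, and put
$$
c_d:=\inf_{\deg P\le d}\Pp\big(|P(\X)|\le x_d\|P\|\big),\qquad c:=\limsup_{d\to\infty}c_d,
$$
the infimum being over polynomials. Then the law of $\X$ is at least $c$ times the law of $\Ss$.
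\end{prop}

\begin{proof}
Choose polynomials $P_1,P_2,\dots$ of norm one such that every polynomial of norm one is a pointwise limit of them on the set $\{\Omega<\infty\}$. This is possible by \eqref{decay} and the separability of $C_c^\infty$. Let
$$
\sigma_l:=\E\big(|P_l(\X)|^2\,\big|\,\mathcal I\big)\in[0,\infty],
$$
where $\mathcal I$ is the $\sigma$-algebra of translation invariant events. Birkhoff's theorem, applied to truncations, gives almost surely
\begin{equation}\label{birkhoff}
\liminf_{Y\to\infty}\frac1Y\int_0^Y|P_l(\X-y)|^2\,dy\ge\sigma_l .
\end{equation}

Fix $L$, let $d_0\ge1$ bound the degrees of $P_1,\dots,P_L$, and put $r=\lfloor d/d_0\rfloor$. Consider the random polynomial
$$
P^*:=\frac1{\sqrt J}\sum_{j=1}^J\sum_{l=1}^L\varepsilon_{jl}\prod_{i=1}^r\tau_{y_{ij}}P_l .
$$
Here the $\varepsilon_{jl}$ are standard complex Gaussians and the $y_{ij}$ are uniform on $[0,Y]$, all independent of each other and of $\X$. Every realization of $P^*$ has degree at most $d$. By \eqref{mixing}, $\E\|P^*\|^2\to L$ as $Y\to\infty$, and this mean does not depend on $J$.

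Given $\X$ and the $y_{ij}$, the value $P^*(\X)$ is a complex Gaussian of variance
$$
W=\frac1J\sum_{j=1}^J\sum_{l=1}^L\prod_{i=1}^r|P_l(\X-y_{ij})|^2 .
$$
Apply the definition of $c_d$ to each realization and average. For any $B>0$ this gives
$$
c_d\le\Pp(\|P^*\|>B)+\Pp\big(|P^*(\X)|\le x_dB\big)\le\frac{\E\|P^*\|^2}{B^2}+\E\min\Big(1,\frac{x_d^2B^2}W\Big).
$$
As $J\to\infty$, the law of large numbers gives $W\to\sum_l\big(\frac1Y\int_0^Y|P_l(\X-y)|^2dy\big)^r$. Letting $Y\to\infty$ next and using \eqref{birkhoff}, we obtain
$$
c_d\le\frac L{B^2}+\E\min\Big(1,\frac{x_d^2B^2}{\sum_{l\le L}\sigma_l^r}\Big).
$$
If some $\sigma_l>1$ with $l\le L$, the denominator grows exponentially in $d$, while $x_d$ does not. Let $d\to\infty$, then $B\to\infty$, then $L\to\infty$. We conclude that the invariant event $E=\{\sigma_l\le1\text{ for all }l\}$ has probability at least $c$.

If $c>0$, the process $\X$ conditioned on $E$ is admissible, and
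$$
\E\big(|P_l(\X)|^2\,\big|\,E\big)=\E(\sigma_l\,|\,E)\le1 .
$$
By Fatou's lemma the conditioned process satisfies \eqref{dom}. By Theorem \ref{sine} it is $\Ss$.
\end{proof}

\subsection{}
The results of Section 1.1 now follow.

\begin{proof}[Proof of Theorems \ref{main} and \ref{proportion}]
Let $F\ne0$, and pass to a sequence of $T$ along which $\Pp(|D_F|\le x\|F\|)$ tends to its lower limit and $\Z_T\to\X$. By Lemma \ref{poly}, \eqref{sinebound} and Chebyshev's inequality,
\begin{equation}\label{lower}
\liminf_{T\to\infty}\Pp\big(|D_F(t)|\le x\|F\|\big)\ge\Pp\big(|F(\X)|<x\|F\|\big)\ge c^*(1-x^{-2}).
\end{equation}
In the other direction, for any limit process $\X$ and any polynomial $P$, Lemma \ref{poly} gives
$$
\liminf_{T\to\infty}\Pp\big(|D_P(t)|\le x_d\|P\|\big)\le\Pp\big(|P(\X)|\le x_d\|P\|\big).
$$
By Proposition \ref{amplify}, the upper limit in $d$ of the quantity in Theorem \ref{proportion} is therefore at most $c^*$. Together with \eqref{lower}, this proves that theorem.

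If \eqref{tail} holds, Theorem \ref{proportion} with $x_d=d$ gives $c^*=1$, which is the GUE Conjecture by Lemma \ref{limits}. If $c^*=1$, then \eqref{lower} gives \eqref{tail} with the bound $x^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
Theorem \ref{proportion} gives $c^*\ge c$. Let $I=[0,b+1]$, and let $K_I$ be the sine kernel operator on $L^2(I)$, which has norm less than one. The density for $\Ss\cap I$ to be exactly $\{y,y'\}$ is $\det(1-K_I)$ times a $2\times2$ minor of the kernel of $K_I(1-K_I)^{-1}\ge K_I$. It is thus positive for $y\ne y'$.

So for large $T$, with probability bounded below, $\Z_T$ has consecutive real parts $y\in(0,1)$ and $y'\in(y+a,y+b)$. A given pair of ordinates does this only for a set of $t$ of measure at most $2\pi/\log T$. Hence there are $\gg T\log T$ such pairs.
\end{proof}

\section{Almost primes: a proof of Theorem \ref{variance}}\label{5}

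\subsection{}
For $F\in\mathcal W_k$ put $\nu(F):=\frac1{k!}\int F_k\,du/u$. Then
$$
TM_T(F)=\sum_n\frac{a_F(n)}n\to\nu(F),\qquad\|F\|^2\le\nu(F).
$$
With $s=1/2+it$, we have $\int_0^\infty A(y)y^{-s-1}dy=D_F(t)\big((1+1/T)^s-1\big)/s$. By Plancherel's theorem the best main term removes exactly the frequencies $|t|\le\sqrt T$. As $F$ is real,
\begin{equation}\label{planch}
TV_T(F)=\frac1\pi\int_{T^{-1/2}}^\infty|D_F(vT)|^2\,\omega_T(v)\,dv ,
\end{equation}
where
$$
\omega_T(v):=T^2\bigg|\frac{(1+1/T)^{1/2+ivT}-1}{1/2+ivT}\bigg|^2\ll\min(1,v^{-2}).
$$
The weight $\omega_T(v)$ tends to $(\sin(v/2)/(v/2))^2$ locally uniformly on $(0,\infty)$, and this limit has integral $\pi$.

Let $\X$ be any limit process. Keeping only $1\le v\le2$ in \eqref{planch}, and using Lemma \ref{poly} and Fatou's lemma, we find
\begin{equation}\label{restricted}
\E|F(\X)|^2\ll C_k\,\nu(F)\qquad(F\in\mathcal W_k),
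\end{equation}
with an absolute constant. We extend this to general profiles at the cost of a logarithm.

\begin{lem}\label{layers}
Let $G$ be a profile with a single component $G_k$, where $k\ge1$, supported in $[1/B,B]^k$. Then
$$
\big(\E|G(\X)|^2\big)^{1/2}\ll_B C_k^{1/2}\,(1+\|G\|)\log(2+\sup|G_k|).
$$
\end{lem}

\begin{proof}
We may suppose $G$ is real. Take a smooth partition of unity
$$
1=\psi_0(y)+\sum_{j\ge1}\big(\psi_j(y)+\psi_j(-y)\big)
$$
by non-negative functions, with $\psi_0$ supported in $[-2,2]$ and $\psi_j$ in $[2^{j-1},2^{j+1}]$.

For $j\ge1$, the function $2^{-j-1}|G|\,\psi_j(\pm G)$ is zero or lies in $\mathcal W_k$. By Chebyshev's inequality its value of $\nu$ is at most $4^{1-j}\|G\|^2$. By \eqref{restricted}, each piece $G\psi_j(\pm G)$ thus contributes $O(C_k^{1/2}\|G\|)$. There are $O(\log(2+\sup|G_k|))$ non-zero pieces.

For the remaining piece, take a smooth $0\le\chi\le1$ that equals $1$ on $[1/B,B]$ and is supported in $[1/2B,2B]$. Then
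$$
G\psi_0(G)=4\big(\tfrac14G\psi_0(G)+\tfrac12\chi^{\otimes k}\big)-2\chi^{\otimes k}.
$$
The function in parentheses and $\chi^{\otimes k}$ both lie in $\mathcal W_k$, and for each $\nu\le(2\log2B)^k/k!\le4B^2$. Apply \eqref{restricted} once more.
\end{proof}

\subsection{}
We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{variance}]
Suppose $C_k\le e^{o(k)}$. Let $P$ be a polynomial of degree $d$ and norm one, and let $G=\prod_{i\le r}\tau_{y_i}P$. The components of $G$ have degree at most $dr$. They are supported in cubes $[1/B,B]^k$ and bounded by $(dr)!\,B^r$, where $B$ depends only on $P$. Summing Lemma \ref{layers} over the components, and noting that $|G_0|\le\|G\|$, we get
$$
\E\prod_{i=1}^r|P(\X-y_i)|^2\le e^{o(r)}\big(1+\|G\|^2\big),
$$
uniformly in the $y_i$.

Average over $y_1,\dots,y_r\in[0,Y]$. By Jensen's inequality and stationarity, the left side becomes
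$$
\E\Big(\frac1Y\int_0^Y|P(\X-y)|^2\,dy\Big)^r\ge\big(\E|P(\X)|^2\big)^r .
$$
By \eqref{mixing}, the right side tends to $2e^{o(r)}$ as $Y\to\infty$. Taking $r$-th roots and letting $r\to\infty$ gives $\E|P(\X)|^2\le1$. So every limit process satisfies \eqref{dom}, and the GUE Conjecture follows from Theorem \ref{sine} and Lemma \ref{limits}.

For the converse, assume RH and the GUE Conjecture. On RH, \cite[Th.~1.1]{Ro1} states that
$$
\Pp\Big(\sum_{z\in\Z_U}\frac1{1+z^2}\ge x\Big)\ll e^{-Cx\log x}\qquad(x,U\ge2),
$$
with absolute constants. So every moment of $\Omega(\Z_U)$ is bounded uniformly in $U$.

Fix $F\in\mathcal W_k$, and let $T^\theta$ bound the length of $D_F$, with $\theta>1$. The Dirichlet polynomial attached to $F$ and $T$ is also the one attached to $F(u\log U/\log T)$ and $U$. For $\sqrt T\le U\le T^\theta$, the bound \eqref{pointwise} therefore gives $\frac1U\int_U^{2U}|D_F|^4\,dt\ll_F1$. For $U>T^\theta$, the mean value theorem gives $\frac1U\int_U^{2U}|D_F|^2\,dt\ll_F1$.

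If $U=vT$ with $v$ fixed, the rescaled profile tends to $F$ in every $C^j$. By Lemma \ref{poly} and the fourth moment bound,
$$
\frac1{vT}\int_{vT}^{2vT}|D_F(t)|^2\,dt\to\E|F(\Ss)|^2 .
$$
Summing over dyadic ranges, $\int_{T^{-1/2}}^v|D_F(wT)|^2\,dw$ is $O_F(v)$ uniformly, and tends to $v\,\E|F(\Ss)|^2$ for each $v$. Inserting this in \eqref{planch} and using \eqref{sinebound}, we conclude that
$$
\lim_{T\to\infty}TV_T(F)=\E|F(\Ss)|^2\le\|F\|^2\le\nu(F)=\lim_{T\to\infty}TM_T(F).
$$
Thus $C_k\le1$.
\end{proof}

\end{document}
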